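\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemm}[defi]{Lemma}

\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\rem}{\noindent{\bf Remark. }}
\newcommand{\eop}[1]{{\hfill\fbox{\bf #1}}\medskip}
\newcommand{\FF}{{\mathbb F}_p}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Negatively curved pseudomanifolds of every dimension\\
with higher property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $n\geq 3$. We construct a closed orientable locally
CAT$(-1)$ pseudomanifold of dimension $n$ whose fundamental group has
no cohomology in degrees $1,\dots,n-2$, with coefficients in any
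unitary representation. It is a branched cover of the $n$-sphere, all
of whose links of dimension at least $2$ are good expanders without
short full cycles. The main step is to control the short relations in
certain finite $p$-groups whose nilpotency class does not depend on
$p$. For this we introduce {\it weighted projections}, which detect one
deep factor in a product.\footnote{{\bf AMS codes:} 20 F 67, 22 D 55,
20 J 06, 20 D 15, 05 E 45. {\bf Keywords:} pseudomanifold, negative
curvature, higher property (T), systolic complex, coset complex.}
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $M$ be a {\it closed pseudomanifold} of dimension $n$. This means
that $M$ is a finite simplicial complex, equal to the union of its
$n$-simplices (the {\it chambers}), that every $(n-1)$-simplex lies in
exactly two chambers, and that one can travel between any two chambers
by crossing $(n-1)$-simplices. Suppose that $M$ has a locally
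CAT$(-1)$ metric. Such spaces arise by filling the cusps of hyperbolic
manifolds, or as branched covers (see \cite{MS,FM,Hag,JS}). We ask how
much of the unitary cohomology of the hyperbolic group $\pi_1M$ can
vanish.

As in \cite{BaS} (see also \cite{DGLT}), a group $\Gamma$ has {\it
property} $[T_m]$ if $H^j(\Gamma,V)=0$ for $1\leq j\leq m$ and every
unitary representation $V$. For countable groups, $[T_1]$ is Kazhdan's
property (T). The classical examples with $m$ large act on buildings of
high rank \cite{Gar,DJ}. In negative curvature, the classical spaces
with Kazhdan fundamental group are the closed quaternionic and Cayley
hyperbolic manifolds (see \cite{BHV}). Their dimension is a multiple of
$4$, and they have nonzero real cohomology in degree $4$ or $8$.
Manning and Ruffoni \cite{MR} built negatively curved
$3$-pseudomanifolds whose groups contain infinite Kazhdan subgroups,
and asked whether the whole group can have property (T)
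\cite[Question 6.5]{MR}.

Our first aim is to solve this problem in every dimension $n$, and in
all degrees up to $n-2$ at once.

\begin{theo}\label{theo:main}
For every $n\geq 3$, there is a closed orientable pseudomanifold $M$ of
dimension $n$, with a piecewise hyperbolic locally {\rm CAT}$(-1)$
metric, such that $\pi_1M$ has property $[T_{n-2}]$.
\end{theo}

The group $\pi_1M$ is torsion free and hyperbolic, of cohomological
dimension $n$. For our examples the range of degrees is exact, since
their $\ell^2$-Betti number of degree $n-1$ is positive. They have
finite covers of unbounded degree (Proposition \ref{prop:complements}),
none of which has rational homology in degrees $1,\dots,n-2$. They are
not manifolds: the links of the simplices of codimension $3$ are
surfaces of large genus.

\medskip
Our second aim is the combinatorial statement behind Theorem
\ref{theo:main}. A simplicial complex is {\it $k$-large} if it is flag
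and if every cycle of length $4,\dots,k-1$ in it has a diagonal. Let
$L$ be a finite connected pure complex of positive dimension. Weight
each edge by the number of chambers containing it, and let $\lambda(L)$
be the second largest eigenvalue of the resulting random walk on the
vertices.

\begin{theo}\label{theo:comb}
Let $n\geq 3$, $k\geq 6$ and $\epsilon>0$. There is a $k$-large closed
orientable pseudomanifold $M$ of dimension $n$, which is a regular
branched cover of the $n$-sphere, such that every link $L$ of dimension
at least $2$ in $M$ is connected and satisfies $\lambda(L)\leq\epsilon$.
\end{theo}

Links of dimension $1$ have to be left out, since they are cycles of
length at least $k$.

Large pseudomanifolds of all dimensions are due to Januszkiewicz and
\'Swi\k{a}tkowski \cite{JS}, who obtained them from simplices of finite
groups with many retractions (see also \cite{Hag,ABJ}). On the other
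hand, coset complexes of $p$-groups of bounded class have expanding
links when $p$ is large, as in the work of Ershov and Jaikin-Zapirain
\cite{EJ} and of Kaufman and Oppenheim \cite{KO}. Caprace, Conder,
Kaluba and Witzel \cite{CCKW} combined this with negative curvature for
triangles of groups. The difficulty in higher dimension is that
bounding the class creates central elements, and that commuting
elements tend to create cycles of length $4$.

\medskip
Our third aim is to overcome this difficulty. Let $S$ be a set with
$n+1$ elements, let $1=c_1\leq c_2\leq\dots\leq c_{n+1}$ be integers,
and let $p>c_{n+1}$ be a prime. Let $Q$ be the largest group with
generators $(x_a)_{a\in S}$ in which, for every nonempty $I\subset S$,
the subgroup $Q_I=\langle x_a : a\in I\rangle$ has exponent $p$ and
nilpotency class at most $c_{|I|}$. Let $\widehat Q$ be the direct
limit of the groups $Q_I$, $I\neq S$, along their inclusions.

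\begin{theo}\label{theo:relations}
Given $n$ and $k$, one can choose $c_1,\dots,c_{n+1}$ so that the
following holds for every prime $p>c_{n+1}$. If each of $h_1,\dots,h_k$
lies in some $Q_I$ with $I\neq S$, and if $h_1\cdots h_k=1$ in $Q$,
then $h_1\cdots h_k=1$ in $\widehat Q$.
\end{theo}

The point is that the $c_s$ do not depend on $p$. The idea of detecting
short words by retractions comes from \cite{JS,ABJ}. We replace the
retractions by maps $Q\to Q_I$ which read each generator with a weight
depending on the current position. These weights can be taken
polynomial of bounded degree (section \ref{sec:short}). The coset
complex of $Q$ is then $k$-large, and we find $M$ inside it as a full
subcomplex (section \ref{sec:complex}). Only then do we let $p$ tend to
infinity (section \ref{sec:gap}). The constants obtained are enormous,
and we do not try to estimate them.

\section{Nilpotent groups with prescribed classes}
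\label{sec:groups}

Let $S$, $(c_s)$ and $p$ be as in the introduction. We write $I-a$ for
$I\setminus\{a\}$. Let $F$ be the free group on $(x_a)_{a\in S}$, and
$F_I$ the subgroup generated by the $x_a$ with $a\in I$. For
$I\neq\emptyset$, let $R_I$ be the subgroup of $F_I$ generated by the
$p$-th powers and by the term of index $c_{|I|}+1$ of the lower central
series. By definition, $Q$ is the quotient of $F$ by the normal closure
of all the $R_I$. It is a finite $p$-group. We put $Q_\emptyset=\{1\}$.

Recall the Lazard correspondence (see \cite{Laz} or \cite[Chapter
10]{Khu}). The Campbell--Hausdorff formula gives an equivalence between
finite Lie algebras over $\FF$ of class less than $p$ and finite groups
of exponent $p$ and class less than $p$. It matches subalgebras with
subgroups, and preserves the class.

Let $\q$ be the Lie algebra over $\FF$ with generators $(X_a)_{a\in S}$
and the following relations: for every nonempty $I$, all the brackets
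of length more than $c_{|I|}$ in the $X_a$, $a\in I$, are zero.
Comparing universal properties gives $Q=\exp\q$, with $x_a=\exp X_a$.
Moreover $Q_I=\exp\q_I$, where $\q_I$ is generated by the $X_a$ with
$a\in I$. The algebra $\q$ is graded by the degree in each generator.

Since $(c_s)$ is nondecreasing, any map which sends each generator of
$\q$ to a scalar multiple of a generator extends to an endomorphism of
$\q$, hence of $Q$. In particular, killing the generators outside $I$
defines a retraction $r_I:Q\to Q_I$, with $r_I(Q_J)=Q_{I\cap J}$. It
follows that $Q_I\cap Q_J=Q_{I\cap J}$. It also follows that $Q_I$ is
the group attached in the same way to the alphabet $I$ and to
$c_1,\dots,c_{|I|}$.

\subsection{The degree of a function}

For a function $\phi$ on $F$, with values in $\FF$ or in a vector space
over $\FF$, put
$$\Delta_a\phi(g)=\phi(gx_a)-\phi(g).$$
Functions on $Q$ are also viewed as functions on $F$. The following is
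the usual notion of polynomial map (see \cite{Pas}), applied to each
coset of $F_J$.

\begin{defi}{\bf (Degree along $J$).}
For $J\subset S$, let $\deg_J\phi$ be the least integer $d\geq 0$ such
that $\Delta_{a_0}\cdots\Delta_{a_d}\phi=0$ for all $a_0,\dots,a_d$ in
$J$ (and $\infty$ if there is none).
\end{defi}

The degree is unchanged by left translation. It is $0$ exactly when
$\phi$ is constant on every coset $gF_J$. From
$\Delta_a(\phi\psi)=\psi\Delta_a\phi+\phi\Delta_a\psi
+\Delta_a\phi\,\Delta_a\psi$, one gets by induction
$$\deg_J(\phi\psi)\leq\deg_J\phi+\deg_J\psi.$$

\begin{lemm}\label{lem:descent}
If $J\neq\emptyset$ and $\deg_J\phi\leq c_{|J|}$, then
$\phi(g\rho)=\phi(g)$ for all $g\in F$ and $\rho\in R_J$.
\end{lemm}

\dem Put $c=c_{|J|}$, and let $\mathfrak a$ be the augmentation ideal
of $\FF[F_J]$. The ideal $\mathfrak a^{c+1}$ is spanned by the elements
$y(x_{a_0}-1)\cdots(x_{a_c}-1)$ with $y\in F_J$ and $a_i\in J$. Hence
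the linear extension of $\phi$ vanishes on $g\,\mathfrak a^{c+1}$. The
elements $y\in F_J$ with $y-1\in\mathfrak a^{c+1}$ form a subgroup. It
contains the commutators of weight $c+1$. It also contains the $p$-th
powers, since $y^p-1=(y-1)^p$ and $p>c$. So it contains $R_J$.
\eop{\ref{lem:descent}}

\subsection{Coordinates on the cosets}

We shall need to separate cosets by functions of controlled degree. The
cocycle below is a form of the classical Dynkin operator.

\begin{lemm}\label{lem:coord}
For every $b\in S$, there is a map $D_b:Q\to\q$ with $D_b(1)=0$ such
that
\begin{enumerate}
\item $D_b(g)=D_b(g')$ if and only if $g^{-1}g'\in Q_{S-b}$,
\item $\deg_J D_b\leq c_{|J|}$ for every nonempty $J\subset S$.
\end{enumerate}
\end{lemm}

\dem Let $\partial$ be the derivation of $\q$ which multiplies a
homogeneous element by its degree in $X_b$. These degrees are less than
$p$, so the kernel of $\partial$ is $\q_{S-b}$. The Lie algebra
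$\q\otimes\FF[\eta]/(\eta^2)$ has the same class as $\q$, and its group
is the semidirect product of the abelian group $\exp(\eta\q)$ by $Q$.
The Lie morphism $Y\mapsto Y+\eta\,\partial Y$ gives a morphism from
$Q$ to this group, which we write $g\mapsto\exp(\eta D_b(g))\,g$. Then
$$D_b(gh)=D_b(g)+\Ad(g)D_b(h),$$
and $D_b(\exp Y)=0$ if and only if $\partial Y=0$. This proves (1).

The element $D_b(x_a)$ is $X_a$ if $a=b$, and $0$ otherwise. By the
cocycle identity,
$$\Delta_{a_0}\cdots\Delta_{a_d}D_b(g)=
\Ad(g)\,(\Ad x_{a_0}-1)\cdots(\Ad x_{a_{d-1}}-1)\,D_b(x_{a_d}).$$
If all the $a_i$ lie in $J$, the vector to which $\Ad(g)$ is applied is
a combination of brackets of length at least $d+1$ in $\q_J$. It is
zero for $d=c_{|J|}$.
\eop{\ref{lem:coord}}

A {\it $b$-coordinate} is a function $\psi:Q\to\FF$ obtained by
composing $D_b$ with a linear form. Since the subgroups $Q_{S-b}$ have
trivial intersection, the coordinates separate the points of $Q$.

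\section{Short relations}
\label{sec:short}

The notation is that of section \ref{sec:groups}. Our goal here is
Theorem \ref{theo:relations}. We first construct many maps from $Q$ to
$Q_I$. We then use them to show that a product of few deep elements is
never trivial.

\subsection{Weighted projections}

\begin{prop}\label{prop:proj}
Let $I$ be a nonempty proper subset of $S$. For $a\in I$, let
$f_a:Q\to\FF$ be constant on every coset $gQ_I$. For $J\subset S$, let
$w_J$ be the maximum of $\deg_Jf_a$ over $a\in I\cap J$, with $w_J=0$
if $I\cap J$ is empty. Assume that
$$c_{|J|-1}(w_J+1)\leq c_{|J|}\qquad
\mbox{whenever $J\not\subset I$ and $|J|\geq 2$.}$$
Then there is a map $\Phi:Q\to Q_I$ with $\Phi(1)=1$ and
\begin{equation}\label{eq:proj}
\Phi(gx_a)=\Phi(g)\,x_a^{f_a(g)}\ \ \mbox{if } a\in I,\qquad
\Phi(gx_a)=\Phi(g)\ \ \mbox{if } a\notin I.
\end{equation}
For every coordinate $\psi$ and every $J\not\subset I$ with $|J|\geq2$,
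it satisfies
\begin{equation}\label{eq:degree}
\deg_J(\psi\circ\Phi)\leq c_{|J|-1}(w_J+1).
\end{equation}
\end{prop}

We call $\Phi$ the {\it weighted projection} to $Q_I$ with weights
$(f_a)$. When all the weights are $1$, it is $r_I$. In general it is
not a morphism, but (\ref{eq:proj}) gives
\begin{equation}\label{eq:cosets}
\Phi(gQ_J)\subset\Phi(g)\,Q_{I\cap J}.
\end{equation}

\dem Since $F$ is free, (\ref{eq:proj}) defines a map $\Phi:F\to Q_I$
with $\Phi(1)=1$. We must show that it factors through $Q$.

Fix $J$, and put $w=w_J$. We claim that if $\psi:Q\to\FF$ is any
function with $\deg_{I\cap J}\psi\leq d<p$, then
$\deg_J(\psi\circ\Phi)\leq d(w+1)$. This is clear for $d=0$, and we
argue by induction. For $a\in J\setminus I$, one has
$\Delta_a(\psi\circ\Phi)=0$. For $a\in I\cap J$, Newton's formula gives
$$\Delta_a(\psi\circ\Phi)=
\sum_{j=1}^{d}\binom{f_a}{j}\,(\Delta_a^j\psi)\circ\Phi .$$
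As $j<p$, the binomial coefficient is a polynomial of degree $j$ in
$f_a$. Also $\deg_{I\cap J}\Delta_a^j\psi\leq d-j$. So the $j$-th term
has degree at most $jw+(d-j)(w+1)=d(w+1)-j$ along $J$. The claim
follows. If $J\not\subset I$, then $|I\cap J|<|J|$, so the claim and
Lemma \ref{lem:coord} give (\ref{eq:degree}).

Next we check that $\Phi(g\rho)=\Phi(g)$ for $g\in F$ and
$\rho\in R_J$. This is obvious if $J$ misses $I$. If $J\subset I$, the
weights are constant on $gF_J$. Hence
$y\mapsto\Phi(g)^{-1}\Phi(gy)$ is a morphism from $F_J$ to $Q_J$, and
it kills $R_J$ because $Q_J$ has exponent $p$ and class at most
$c_{|J|}$. In the remaining case, $J\not\subset I$ and $|J|\geq2$. Then
(\ref{eq:degree}), the assumption and Lemma \ref{lem:descent} show that
every coordinate takes the same value at $\Phi(g\rho)$ and at
$\Phi(g)$.

Finally, the weights are functions on $Q$. Induction on the length of
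$h\in F$ therefore gives $\Phi(g\rho h)=\Phi(gh)$. So $\Phi$ is
constant on the cosets of the normal closure of the $R_J$.
\eop{\ref{prop:proj}}

\subsection{Reduced chains}

\begin{defi}{\bf (Depth and reduced chains).}
The {\rm depth} of $h$ in $Q_I$ is the least number of factors needed
to write $h$ as a product of elements of subgroups $Q_J$ with
$J\subsetneq I$ (and $\infty$ if this is impossible).

A {\rm chain} of length $m$ is a sequence $(I_t,h_t)_{1\leq t\leq m}$,
where $I_t$ is a nonempty proper subset of $S$ and $h_t\in Q_{I_t}$. It
is {\rm reduced} if each $h_t$ has depth more than $m$ in $Q_{I_t}$,
and if neither of two consecutive sets $I_t,I_{t+1}$ contains the
other.
\end{defi}

When $|I|=1$, every nontrivial element of $Q_I$ has infinite depth. Any
block of consecutive terms of a reduced chain is again reduced.

\begin{prop}\label{prop:detect}
Let $m\geq1$, and assume that $c_s\geq m!\,c_{s-1}^{\,m}$ for
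$2\leq s\leq|S|$. Let $(I_t,h_t)_{1\leq t\leq m}$ be a reduced chain,
and let $I$ be maximal for inclusion among $I_1,\dots,I_m$. Then there
is a weighted projection $\Phi$ to $Q_I$ such that
\begin{enumerate}
\item $\Phi(h_1\cdots h_m)$ lies in no $Q_J$ with $J\subsetneq I$,
\item $\deg_J(\psi\circ\Phi)\leq m!\,c_{|J|-1}^{\,m}$ for every
coordinate $\psi$ and every $J\not\subset I$ with $|J|\geq2$.
\end{enumerate}
In particular $h_1\cdots h_m\neq1$ in $Q$.
\end{prop}

\dem We use induction on $m$. Put $g_0=1$ and $g_t=h_1\cdots h_t$, and
fix $u$ with $I_u=I$. Let $E$ be the set of indices $t\neq u$ with
$I_t=I$. It is empty when $m=1$.

\medskip
\noindent{\bf Step 1}: Separating two cosets of $Q_I$.

For each $t\in E$, we construct a letter $a_t\in I$ and a function
$\phi_t:Q\to\FF$, constant on every coset $gQ_I$, such that
$\phi_t(g_t)=0$, $\phi_t(g_u)=1$, and
\begin{equation}\label{eq:phi}
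\deg_J\phi_t\leq(m-1)!\,c_{|J|-1}^{\,m-1}\qquad
\mbox{whenever $a_t\in J$ and $|J|\geq2$.}
\end{equation}

Assume first that $t<u$. Since the chain is reduced, one has
$I_{t+1}\not\subset I$, and so $t+1<u$. Choose $I'$ containing
$I_{t+1}$ and maximal among $I_{t+1},\dots,I_{u-1}$. Then
$I'\not\subset I$, and $I\not\subset I'$ by the maximality of $I$. Pick
$$b\in I'\setminus I,\qquad a_t\in I\setminus I'.$$
Apply the induction hypothesis to the block with indices
$t+1,\dots,u-1$. It gives a weighted projection $\Phi'$ to $Q_{I'}$
such that $\Phi'(g_t^{-1}g_{u-1})$ does not lie in
$Q_{I'-b}=Q_{I'}\cap Q_{S-b}$. By Lemma \ref{lem:coord}, some
$b$-coordinate $\psi$ takes the value $1$ at this element. Define
$$\phi_t(g)=\psi\bigl(\Phi'(g_t^{-1}g)\bigr).$$
By (\ref{eq:cosets}) and Lemma \ref{lem:coord}, this function is
constant on the cosets of $Q_{S-b}$, hence on those of $Q_I$. One has
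$\phi_t(g_t)=0$ and $\phi_t(g_u)=\phi_t(g_{u-1})=1$. If $a_t\in J$,
then $J\not\subset I'$, so (\ref{eq:phi}) follows from assertion (2)
for $\Phi'$.

If $t>u$, exchange the roles of $t$ and $u$, and replace the resulting
function $\phi$ by $1-\phi$.

\medskip
\noindent{\bf Step 2}: Isolating the factor $h_u$.

For $a\in I$, let $f_a$ be the product of the $\phi_t$ with $a_t=a$, an
empty product being $1$. By (\ref{eq:phi}), for $|J|\geq2$ one has
$$w_J+1\leq(m-1)\,(m-1)!\,c_{|J|-1}^{\,m-1}+1\leq
m!\,c_{|J|-1}^{\,m-1}.$$
So Proposition \ref{prop:proj} applies. It gives a weighted projection
$\Phi$ satisfying (2).

Write $\Phi(g_m)=y_1\cdots y_m$, with
$y_t=\Phi(g_{t-1})^{-1}\Phi(g_t)$. There are three cases.
\begin{itemize}
\item If $I_t\neq I$, then $y_t\in Q_{I\cap I_t}$ by
(\ref{eq:cosets}), and $I\cap I_t\neq I$ by the maximality of $I$.
\item If $t\in E$, then $f_{a_t}$ vanishes on $g_{t-1}Q_I=g_tQ_I$, so
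$y_t\in Q_{I-a_t}$.
\item If $t=u$, then all the weights are $1$ on $g_{u-1}Q_I=g_uQ_I$, so
$y_u=h_u$.
\end{itemize}
If $\Phi(g_m)$ belonged to some $Q_J$ with $J\subsetneq I$, solving for
$h_u$ would show that its depth in $Q_I$ is at most $m$. This
contradiction proves (1). The last assertion follows, as $\Phi(1)=1$.
\eop{\ref{prop:detect}}

\begin{lemm}\label{lem:reduce}
There is an integer $N=N(n,k)\geq2$, depending only on $n$ and $k$,
with the following property. For every alphabet with at most $n+1$
letters, every chain of length at most $k$ has the same product in
$\widehat Q$ as a reduced chain, possibly empty, of length at most $N$.
\end{lemm}

\dem If a chain of length $m$ is not reduced, one of two moves is
available. If one of $I_t,I_{t+1}$ contains the other, replace the two
terms by their product in the larger group. If $h_t$ has depth at most
$m$, replace it by at most $m$ nontrivial factors, lying in groups
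$Q_J$ with $J\subsetneq I_t$. Neither move changes the product in
$\widehat Q$.

Let $\nu_s$ be the number of terms with $|I_t|=s$. Each move strictly
decreases the vector $(\nu_n,\dots,\nu_1)\in\NN^n$ in the lexicographic
order, and at most doubles the sum of its entries. Consider all the
finite sequences of vectors which obey these two rules and start with a
vector of sum at most $k$. They form a finitely branching tree, which
depends only on $n$ and $k$. It has no infinite branch, since the
lexicographic order is a well ordering. By K\"onig's lemma it is
finite. Any $N\geq2$ bounding the sums of the vectors occurring in it
will do.
\eop{\ref{lem:reduce}}

From now on, we take $N=N(n,k)$ and
\begin{equation}\label{eq:classes}
c_1=1,\qquad c_s=N!\,c_{s-1}^{\,N}\quad(2\leq s\leq n+1).
\end{equation}
In particular $c_s\geq s$, and $p$ is odd.

\medskip
\noindent{\bf Proof of Theorem \ref{theo:relations}:} By Lemma
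\ref{lem:reduce}, the element $h_1\cdots h_k$ of $\widehat Q$ is the
product of a reduced chain of length at most $N$. Its image in $Q$ is
trivial, so this chain is empty by Proposition \ref{prop:detect}.
\eop{\ref{theo:relations}}

\rem With the choice (\ref{eq:classes}), the same proof gives Theorem
\ref{theo:relations} for the group $Q_T$, for every $T\subset S$ with
$|T|\geq2$.

\section{The coset complex and its pseudomanifold}
\label{sec:complex}

We fix $k\geq6$, the classes (\ref{eq:classes}), and a prime
$p>c_{n+1}$. Throughout this section, $T$ is a nonempty subset of $S$.

\subsection{The coset complex}

\begin{defi}{\bf (Coset complex).}
The vertices of {\rm type} $a\in T$ of the simplicial complex $K_T$ are
the cosets $gQ_{T-a}$ with $g\in Q_T$. A set of vertices spans a
simplex if these cosets have a common element.
\end{defi}

The complex $K_T$ is pure of dimension $|T|-1$. We identify its
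chambers with the elements of $Q_T$. It is connected if $|T|\geq2$. Let
$\sigma$ be a simplex, and suppose that the set $I$ of types missing
from $\sigma$ is nonempty. The chambers containing $\sigma$ form a
coset $gQ_I$, and $v\mapsto g^{-1}v\cap Q_I$ is an isomorphism from the
link of $\sigma$ onto $K_I$.

We use the following criterion \cite[Corollary 1.5]{JS}. For $k\geq6$,
a simplicial complex is $k$-large as soon as the links of its nonempty
simplices are $k$-large and its closed edge paths of length less than
$k$ are null-homotopic.

\begin{prop}\label{prop:large}
The complex $K_T$ is $k$-large.
\end{prop}

\dem If $|T|=1$, then $K_T$ is discrete. Let $|T|\geq2$. By induction
and the criterion, it suffices to show that a closed edge path
$v_1,\dots,v_m,v_{m+1}=v_1$ with $m<k$ lifts to a closed path in the
universal cover $\widetilde K$ of $K_T$.

Let $I\subsetneq T$ and $h\in Q_I$. The chambers $g$ and $gh$ have the
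same vertices with types in $T\setminus I$. If $C$ is a chamber of
$\widetilde K$ above $g$, let $C\cdot h$ be the unique chamber above
$gh$ which shares with $C$ its vertices of these types. This defines
right actions of the groups $Q_I$, compatible with their inclusions.
Hence their direct limit $\widehat Q_T$ acts on the set of chambers of
$\widetilde K$.

Let $a_t$ be the type of $v_t$. Choose $g_t\in v_t\cap v_{t+1}$ for
$1\leq t\leq m$, and put $g_0=g_m$. Then $h_t=g_{t-1}^{-1}g_t$ lies in
$Q_{T-a_t}$, and $h_1\cdots h_m=1$ in $Q_T$. By Theorem
\ref{theo:relations}, this equality holds in $\widehat Q_T$. So if $C$
lies above $g_0$, the sequence of chambers $C\cdot h_1\cdots h_t$
returns to $C$ for $t=m$. Its terms of index $t-1$ and $t$ share a
vertex above $v_t$, and these vertices form a closed lift of the path.
\eop{\ref{prop:large}}

\subsection{A full pseudomanifold in the coset complex}

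Let $H_T$ be the subgroup of $Q_T$ generated by the elements
$x_ax_b^{-1}$ with $a,b\in T$. The coset $H_Tx_a$ does not depend on
$a\in T$. It is disjoint from $H_T$, as one sees from the morphism
$Q\to\FF$ which sends every generator to $1$.

\begin{defi}{\bf (The pseudomanifold).}
Let $P_T=H_T\sqcup H_Tx_a$, and let $M_T$ be the union of the chambers
of $K_T$ which belong to $P_T$. Those in $H_T$ are called {\rm even},
and the other ones {\rm odd}.
\end{defi}

Let $I$ be a nonempty subset of $T$. A map $T\to I$ which is the
identity on $I$ induces a retraction $Q_T\to Q_I$, which we call a {\it
folding}. It sends $H_T$ onto $H_I$ and $P_T$ onto $P_I$. Therefore
\begin{equation}\label{eq:trace}
H_T\cap Q_I=H_I,\qquad P_T\cap Q_I=P_I.
\end{equation}

\begin{lemm}\label{lem:links}
The type preserving automorphisms of the pair $(K_T,M_T)$ act
transitively on $P_T$. If $\sigma$ is a simplex of $M_T$ whose set $I$
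of missing types is nonempty, then the pair of its links in $K_T$ and
in $M_T$ is isomorphic to $(K_I,M_I)$.
\end{lemm}

\dem Left translations by $H_T$ preserve $P_T$, and are transitive on
the even chambers and on the odd ones. Let $\tau$ be the automorphism
of $Q_T$ which inverts every generator, and fix $a\in T$. The bijection
$g\mapsto x_a\tau(g)$ permutes the cosets of each $Q_I$, so it defines
a type preserving automorphism of $K_T$. Since
$$x_a\,\tau(x_bx_d^{-1})\,x_a^{-1}=(x_ax_b^{-1})(x_dx_a^{-1}),$$
one has $x_a\tau(H_T)=H_Tx_a$. So this automorphism exchanges $H_T$ and
$H_Tx_a$. This proves transitivity. We may then assume that $\sigma$ is
a face of the chamber $1$, and the second assertion is
(\ref{eq:trace}).
\eop{\ref{lem:links}}

\begin{prop}\label{prop:pseudo}
If $|T|\geq2$, then $M_T$ is a closed orientable pseudomanifold, and a
regular branched cover of the sphere of dimension $|T|-1$.
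\end{prop}

\dem One has $P_{\{a\}}=\{1,x_a\}$. By Lemma \ref{lem:links} and its
proof, every simplex of codimension $1$ lies in exactly two chambers,
one even and one odd. If $g$ is even, then $g$, $gx_a$ and
$gx_ax_b^{-1}$ are successively adjacent, so any chamber can be reached
from any other. Order $T$, orient the even chambers by the types of
their vertices, and give the odd ones the opposite orientation. This
orients $M_T$.

The group $H_T$ has two orbits of chambers, and one orbit of proper
faces for each set of types. So $H_T\backslash M_T$ is the union of two
simplices along their boundary. Since $H_{\{a\}}$ is trivial, the
action is free outside the skeleton of codimension $2$.
\eop{\ref{prop:pseudo}}

\begin{prop}\label{prop:full}
Every simplex of $K_T$ whose vertices lie in $M_T$ is contained in
$M_T$. Consequently $M_T$ is $k$-large.
\end{prop}

\dem We use induction on $|T|$, the case $|T|=1$ being clear. Consider
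first an edge of $K_T$ with vertices $v,v'$ in $M_T$, of types
$a\neq b$. By Lemma \ref{lem:links}, we may assume that $v=Q_{T-a}$.
Every vertex of $M_T$ lies in an even chamber, so $v'=gQ_{T-b}$ with
$g\in H_T$. Since $v$ meets $v'$, we can write $g=yz$ with
$y\in Q_{T-a}$ and $z\in Q_{T-b}$. We look for an element of $P_T$ in
$v\cap v'$.

If $|T|\geq3$, pick $d\in T$ different from $a$ and $b$. Let $\pi$ be
the folding onto $Q_{T-a}$ which sends $x_a$ to $x_d$. It maps
$Q_{T-b}$ into itself. So $\pi(g)=y\,\pi(z)$ lies in $v\cap v'$, and it
belongs to $H_T$.

If $T=\{a,b\}$, then $g=(x_ax_b^{-1})^m$ for some $m\in\FF$.
Abelianizing gives $y=x_b^{-m}$ and $z=x_a^m$. Modulo brackets of
length at least $3$,
$$\log g=m(X_a-X_b)-\frac m2\,[X_a,X_b],\qquad
\log(yz)=m(X_a-X_b)+\frac{m^2}2\,[X_a,X_b].$$
As $c_2\geq2$, this forces $m=0$ or $m=-1$. In the first case
$v\cap v'$ contains $1$, and in the second it contains $x_b$. Both lie
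in $P_T$.

Now let $\sigma$ be any simplex with vertices in $M_T$, and let $v$ be
one of them. By the case of edges, the other vertices lie in the link
of $v$ in $M_T$. By Lemma \ref{lem:links} and induction, they span a
simplex of this link. Hence $\sigma\subset M_T$.

So $M_T$ is a full subcomplex of $K_T$. A full subcomplex of a
$k$-large complex is $k$-large by definition, and we conclude by
Proposition \ref{prop:large}.
\eop{\ref{prop:full}}

\section{The spectral gap of the links}
\label{sec:gap}

This is where we use that the classes do not depend on $p$. Define
$$\epsilon_1(p)=0,\qquad
\epsilon_c(p)=\sqrt{\epsilon_{c-1}(p)+1/p}\,.$$
For fixed $c$, the number $\epsilon_c(p)$ tends to $0$ as $p$ tends to
infinity. The next lemma is a variant of the estimates of
\cite[Section 4]{EJ}.

\begin{lemm}\label{lem:angle}
Let $G$ be a finite $p$-group of class at most $c$, generated by two
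subgroups $A$ and $B$. Let $V$ be a finite dimensional unitary
representation of $G$ without nonzero invariant vector. If $u\in V$ is
fixed by $A$ and $v\in V$ is fixed by $B$, then
$$|\langle u,v\rangle|\leq\epsilon_c(p)\,\|u\|\,\|v\|.$$
\end{lemm}

\dem By the Cauchy--Schwarz inequality, we may assume that $V$ is
irreducible, of dimension $d$. If $d=1$, then $A$ or $B$ acts
nontrivially, so $u$ or $v$ is zero. This covers the case $c=1$.

Otherwise $d\geq p$, and we may assume that $u,v$ are unit vectors. By
Schur's lemma, the centre of $G$ acts trivially by conjugation on the
space of traceless endomorphisms of $V$, and $G$ has no nonzero
invariant vector in that space. Let $\Pi_u,\Pi_v$ be the orthogonal
projections onto the lines of $u,v$. The traceless endomorphisms
$\Pi_u-\frac1d{\rm Id}$ and $\Pi_v-\frac1d{\rm Id}$ are fixed by $A$
and $B$ respectively, and have Hilbert--Schmidt norm at most $1$. Their
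scalar product is $|\langle u,v\rangle|^2-1/d$. By induction on $c$, it
is at most $\epsilon_{c-1}(p)$.
\eop{\ref{lem:angle}}

\begin{prop}\label{prop:gap}
If $|T|\geq3$, then $\lambda(M_T)\leq\epsilon_c(p)$, where $c=c_{n+1}$.
\end{prop}

\dem Put $s=|T|$, and let $\phi$ be a real function on the vertices of
$M_T$. For $g\in P_T$, let $\phi_a(g)$ be its value at the vertex of
type $a$ of the chamber $g$. Let $\EE$ denote the average over $P_T$,
and let $W$ be the operator of the random walk. With respect to the
stationary measure,
$$\|\phi\|^2=\frac1s\sum_a\EE(\phi_a^2),\qquad
\langle W\phi,\phi\rangle=
\frac1{s(s-1)}\sum_{a\neq b}\EE(\phi_a\phi_b).$$
Assume that $\phi$ has mean zero. Write $\phi_a=m_a+\phi'_a$ with
$m_a=\EE(\phi_a)$. Then $\sum_am_a=0$, so
$\sum_{a\neq b}m_am_b\leq0$.

Let $a\neq b$, and pick a third letter $d\in T$. The bijection
$g\mapsto gx_d$ from the even chambers to the odd ones preserves the
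vertices of types $a$ and $b$. So every average involving only $\phi_a$
and $\phi_b$ may be taken over $H_T$. On this group, $\phi'_a$ and
$\phi'_b$ have mean zero, and are invariant on the right under
$H_{T-a}$ and $H_{T-b}$ respectively. These two subgroups generate
$H_T$, since $x_ax_b^{-1}=(x_ax_d^{-1})(x_dx_b^{-1})$. Lemma
\ref{lem:angle} gives
$$\EE(\phi'_a\phi'_b)\leq
\frac{\epsilon_c(p)}2\,\bigl(\EE(\phi_a^2)+\EE(\phi_b^2)\bigr).$$
Summing over $a\neq b$, we get
$\langle W\phi,\phi\rangle\leq\epsilon_c(p)\|\phi\|^2$.
\eop{\ref{prop:gap}}

\noindent{\bf Proof of Theorem \ref{theo:comb}:} The integer
$c=c_{n+1}$ given by (\ref{eq:classes}) depends only on $n$ and $k$.
Choose a prime $p>\max(c,2^n)$ with $\epsilon_c(p)\leq\epsilon$, and
put $M=M_S$. By Lemma \ref{lem:links}, its links of dimension at least
$2$ are isomorphic to complexes $M_T$ with $|T|\geq3$. Propositions
\ref{prop:pseudo}, \ref{prop:full} and \ref{prop:gap} give the result.
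\eop{\ref{theo:comb}}

\section{Curvature and unitary cohomology}
\label{sec:cohomology}

We deduce Theorem \ref{theo:main} from Theorem \ref{theo:comb} and from
two known results. The first is a special case of \cite[Theorem
14.1]{JS}.

\begin{theo}{\bf (Januszkiewicz--\'Swi\k{a}tkowski).}\label{theo:JS}
For every $n$, there is $k(n)\geq6$ such that every finite $k(n)$-large
complex of dimension $n$ is locally {\rm CAT}$(-1)$, when each simplex
is made a regular hyperbolic simplex with edges of length $1$.
\end{theo}

The second is Garland's vanishing theorem \cite{Gar}, in the form
proved for all unitary coefficients in \cite[Theorem 2.5]{BS} (see also
\cite{Zuk} for degree $1$). We state it in terms of random walks.

\begin{theo}{\bf (Garland, Ballmann--\'Swi\k{a}tkowski).}
\label{theo:garland}
Let $L$ be a finite connected pure complex of dimension $n$, and let
$1\leq j\leq n-1$. Assume that the link $L'$ of every $(j-1)$-simplex
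is connected, with $\lambda(L')<\frac1{j+1}$. Then $H^j(L,V)=0$ for
every unitary representation $V$ of $\pi_1L$.
\end{theo}

\noindent{\bf Proof of Theorem \ref{theo:main}:} Let $M$ be given by
Theorem \ref{theo:comb}, with $k=k(n)$ and $\epsilon=1/n$. By Theorem
\ref{theo:JS}, it is locally CAT$(-1)$. By the Cartan--Hadamard theorem
\cite[II.4.1]{BH}, it is aspherical, so that
$H^j(\pi_1M,V)=H^j(M,V)$. If $1\leq j\leq n-2$, the link of a
$(j-1)$-simplex has dimension $n-j\geq2$, and $1/n<1/(j+1)$. Theorem
\ref{theo:garland} applies.
\eop{\ref{theo:main}}

\begin{prop}\label{prop:complements}
Let $M=M_S$ be the pseudomanifold just constructed, and let
$\Gamma=\pi_1M$.
\begin{enumerate}
\item The $\ell^2$-Betti number of $\Gamma$ of degree $n-1$ is
positive. In particular $\Gamma$ does not have property $[T_{n-1}]$.
\item There are connected finite covers of $M$ of arbitrarily large
degree.
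\end{enumerate}
\end{prop}

\dem (1) Put $P_\emptyset=\{1\}$. The number of simplices of $M$ whose
set of missing types is $I$ equals $|P_S|/|P_I|$. One has $|P_I|=2$ if
$|I|=1$, and $|P_I|\geq2p$ if $|I|\geq2$. Since $p>2^n$,
$$(-1)^{n-1}\,\frac{\chi(M)}{|P_S|}\;\geq\;
\frac{n+1}2-1-\frac{2^{n+1}}{2p}\;>\;0.$$
The group $\Gamma$ is infinite, since $M$ is aspherical with nonzero
rational homology in degree $n$. So its $\ell^2$-Betti number of degree
$0$ vanishes, and so do those of degrees $1,\dots,n-2$ by Theorem
\ref{theo:main}. An $n$-cycle of the universal cover has coefficients
of constant modulus, so it is zero if it is square summable. Only the
degree $n-1$ is left. The $\ell^2$ Euler--Poincar\'e formula
\cite[Theorem 1.35]{Luc} shows that the corresponding Betti number is
$|\chi(M)|$.

(2) Write $S=\{0,\dots,n\}$, and let $\ell$ be a positive integer. Let
$\cal A$ be the quotient of the free associative $\FF$-algebra on
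$Z_0,\dots,Z_n$ by the ideal generated by the following words: those of
length more than $\ell$, and, for $1\leq s\leq n$, those of length more
than $c_s$ which involve at most $s$ letters. For a nonempty
$I\neq S$, the units $1+Z_a$ with $a\in I$ generate a group of exponent
$p$ and class at most $c_{|I|}$. So $x_a\mapsto1+Z_a$ defines a
morphism $\widehat Q\to{\cal A}^\times$. Let $Q'$ be the image of
$\widehat Q$ in the finite group $Q\times{\cal A}^\times$.

Take one $n$-simplex for each element of $Q'$. For every $I\neq S$,
glue the simplices $g$ and $g'$ along their faces with types in
$S\setminus I$ when $g^{-1}g'\in Q_I$. The kernel of $Q'\to Q$ meets
these subgroups $Q_I$ trivially. It therefore acts freely on the
resulting complex, with quotient $K_S$. The component $M'$ of the
preimage of $M$ which contains the chamber $1$ is a finite cover of
$M$. As in the proof of Proposition \ref{prop:pseudo}, it contains all
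the chambers of the subgroup of $Q'$ generated by the $x_ax_b^{-1}$.

This subgroup contains the alternating product
$z=x_0x_1^{-1}x_2x_3^{-1}\cdots$ of $2(n+1)$ letters, with indices
taken modulo $n+1$. Since $Z_a^2=0$, the image of $x_a^{-1}$ in
$\cal A$ is $1-Z_a$. The component of degree $2m(n+1)$ of the image of
$z^m$ is thus $\pm(Z_0\cdots Z_n)^{2m}$. A subword of consecutive
letters of this word which involves $s\leq n$ different letters has
length $s\leq c_s$. So this component is nonzero as long as
$2m(n+1)\leq\ell$. Hence the order of $z$, and with it the degree of
$M'$, tends to infinity with $\ell$.
\eop{\ref{prop:complements}}

\begin{thebibliography}{CCKW}{\small

\bibitem[ABJ+]{ABJ}
G.~Arzhantseva, M.~Bridson, T.~Januszkiewicz, I.~Leary, A.~Minasyan,
J.~\'Swi\k{a}tkowski, {\it Infinite groups with fixed point
properties}, Geom. Topol. {\bf 13} (2009), 1229--1263.

\bibitem[BaS]{BaS}
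U.~Bader, R.~Sauer, {\it Higher Kazhdan property and unitary cohomology
of arithmetic groups}, arXiv:2308.06517.

\bibitem[BS]{BS}
W.~Ballmann, J.~\'Swi\k{a}tkowski, {\it On $L^2$-cohomology and
property (T) for automorphism groups of polyhedral cell complexes},
Geom. Funct. Anal. {\bf 7} (1997), 615--645.

\bibitem[BHV]{BHV}
B.~Bekka, P.~de la Harpe, A.~Valette, {\it Kazhdan's property (T)},
Cambridge Univ. Press, 2008.

\bibitem[BH]{BH}
M.~Bridson, A.~Haefliger, {\it Metric spaces of non-positive
curvature}, Springer-Verlag, 1999.

\bibitem[CCKW]{CCKW}
P.-E.~Caprace, M.~Conder, M.~Kaluba, S.~Witzel, {\it Hyperbolic
generalized triangle groups, property (T) and finite simple quotients},
J. Lond. Math. Soc. {\bf 106} (2022), 3577--3637.

\bibitem[DGLT]{DGLT}
M.~De Chiffre, L.~Glebsky, A.~Lubotzky, A.~Thom, {\it Stability,
cohomology vanishing, and nonapproximable groups}, Forum Math. Sigma
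{\bf 8} (2020), e18.

\bibitem[DJ]{DJ}
J.~Dymara, T.~Januszkiewicz, {\it Cohomology of buildings and of their
automorphism groups}, Invent. Math. {\bf 150} (2002), 579--627.

\bibitem[EJ]{EJ}
M.~Ershov, A.~Jaikin-Zapirain, {\it Property (T) for noncommutative
universal lattices}, Invent. Math. {\bf 179} (2010), 303--347.

\bibitem[FM]{FM}
K.~Fujiwara, J.~Manning, {\it {\rm CAT}$(0)$ and {\rm CAT}$(-1)$
fillings of hyperbolic manifolds}, J. Diff. Geom. {\bf 85} (2010),
229--269.

\bibitem[Gar]{Gar}
H.~Garland, {\it $p$-adic curvature and the cohomology of discrete
subgroups of $p$-adic groups}, Ann. of Math. {\bf 97} (1973), 375--423.

\bibitem[Hag]{Hag}
F.~Haglund, {\it Complexes simpliciaux hyperboliques de grande
dimension}, preprint, Orsay, 2003.

\bibitem[JS]{JS}
T.~Januszkiewicz, J.~\'Swi\k{a}tkowski, {\it Simplicial nonpositive
curvature}, Publ. Math. IH\'ES {\bf 104} (2006), 1--85.

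\bibitem[KO]{KO}
T.~Kaufman, I.~Oppenheim, {\it Construction of new local spectral high
dimensional expanders}, Proc. 50th ACM Symp. Theory of Computing
(2018), 773--786.

\bibitem[Khu]{Khu}
E.~Khukhro, {\it $p$-automorphisms of finite $p$-groups}, Lond. Math.
Soc. Lect. Note Ser. {\bf 246}, Cambridge Univ. Press, 1998.

\bibitem[Laz]{Laz}
M.~Lazard, {\it Sur les groupes nilpotents et les anneaux de Lie}, Ann.
Sci. \'Ec. Norm. Sup. {\bf 71} (1954), 101--190.

\bibitem[L\"uc]{Luc}
W.~L\"uck, {\it $L^2$-invariants: theory and applications to geometry
and $K$-theory}, Springer-Verlag, 2002.

\bibitem[MR]{MR}
J.~Manning, L.~Ruffoni, {\it Incubulable hyperbolic $3$-pseudomanifold
groups}, arXiv:2601.02655.

\bibitem[MS]{MS}
L.~Mosher, M.~Sageev, {\it Nonmanifold hyperbolic groups of high
cohomological dimension}, preprint, 1997.

\bibitem[Pas]{Pas}
I.~B.~S.~Passi, {\it Group rings and their augmentation ideals}, Lect.
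Notes in Math. {\bf 715}, Springer-Verlag, 1979.

\bibitem[\.Zuk]{Zuk}
A.~\.Zuk, {\it La propri\'et\'e (T) de Kazhdan pour les groupes
agissant sur les poly\`edres}, C. R. Acad. Sci. Paris {\bf 323} (1996),
453--458.

}
\end{thebibliography}
\end{document}
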